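# Semistable Models of Period Domains

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. A one-dimensional example
3. Notations
4. A convex function on the building
5. Construction of the model
6. Toric charts
7. Proof of theorem 5.4
8. Period domains over finite fields
9. The case of $\mathrm{PGL}_n$

## 1. Introduction

We prove in this paper that every $p$-adic period domain has semistable reduction over a finite extension, and that every period domain over a finite field has a smooth compactification with normal crossings boundary. The construction has three steps. To each point of the period domain we attach a convex function on a Bruhat–Tits building, perturbed so that it has a single minimum. The points whose minimum lies in a given simplex have a model which is a quotient by a torus. These quotients glue, and their singularities are removed by toric modifications.

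Let me recall where the problem comes from. Drinfeld's space over a $p$-adic field $F$ is the complement of the $F$-rational hyperplanes in $\mathbb P^{n-1}$. It is the generic fibre of a semistable formal scheme found by Deligne and Mustafin (cf. [Dr], [Mu]). Each component of the special fibre is a smooth compactification of Drinfeld's space over the residue field, obtained by blowing up all rational linear subspaces (cf. [PS]). This model underlies the uniformization of Shimura curves [Dr], the weight-monodromy theorem for the quotients of Drinfeld's space [It], and the computation of its $p$-adic cohomology [CDN].

Rapoport and Zink [RZ] attach a period domain $\Omega$ to any reductive group, isocrystal $b$ and cocharacter $\mu$. It is the locus of weakly admissible points in a flag variety, and the automorphism group $J(F)$ of $b$ acts on it. Rapoport [Ra] defined analogues over finite fields. One would like to have semistable models of the former and smooth compactifications of the latter. No general theorem provides them, since the residue characteristic is positive. Nor does the blow-up procedure carry over in an evident way, because linear subspaces are now replaced by Schubert varieties, which are in general singular and do not meet cleanly.

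The closest earlier work is that of van der Put and Voskuil [PV]. For split groups and $b=1$, and assuming that all semistable points are stable, they map $\Omega$ to the building and obtain an equivariant formal model with proper components. Without this assumption a point of $\Omega$ determines only a convex subset of the building, a situation studied by Voskuil [Vo]. More recently, Shen and Zhao [SZ] have compared period domains with buildings, and Shram [Sh] has shown that $J(F)$ acts cocompactly on $\Omega$ (cf. also [Mi]). As far as I know, semistable models and smooth compactifications had been obtained only for Drinfeld's spaces and in special cases of a similarly explicit kind.

Our results are the following.

1. After a finite extension of the base field, $\Omega$ is the generic fibre of a strictly semistable formal scheme whose special fibre has proper components. There is no condition on the group, on $b$, on $\mu$ or on $p$ (cf. 5.4).
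2. The model can be made equivariant for any given compact subgroup of $J(F)$. If all semistable points are stable, it can be made equivariant for $J(F)$ itself (cf. 5.4). In general this is impossible (cf. section 2).
3. Every period domain over $\mathbb F_q$ is open and dense in a smooth proper variety over $\overline{\mathbb F}_q$, with complement a strict normal crossings divisor. The action of the finite reductive group extends (cf. 8.1).
4. For $r$ prime to $n$, the period domain of $\mathrm{PGL}_n$ in the Grassmannian $\mathrm{Gr}(r,n)$ needs no ramified extension, and the dual complex of its model is the building (cf. 9.1).

I do not claim that the proper varieties in 1 and 3 are projective, or that the compactification in 3 maps to the flag variety.

Several ideas are borrowed. In the case treated in [PV], our map to the building is essentially theirs. Testing semistability by minimizing a norm is the non-archimedean form of the Kempf–Ness principle (cf. [Bu], [Sh]). Lemma 4.3 is a variant of the description of toric principal bundles by maps to a building [KM]. The blow-up in section 6 is the torific blow-up of Abramovich and de Jong [AJ], and the last step uses the triangulation theorem of [KKMS]. What is added here is the perturbation, which takes care of the points that are not stable, and a system of charts to which these toric methods apply.

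The convex function is introduced in section 4. Section 5 contains the construction of a first model and ends with the statement of the main theorem, which is proved in sections 6 and 7. Sections 8 and 9 treat finite fields and $\mathrm{PGL}_n$.

## 2. A one-dimensional example

Nothing later depends on this example, but it shows why a perturbation is needed.

Let $F$ have valuation $v$ and uniformizer $\varpi$, with $v(\varpi)=1$. Let $J=\mathbb G_m$ act on $\mathbb P^1$ by scaling the coordinate $x$, and let $\Omega=\mathbb A^1$. This is the period domain of ordinary elliptic curves. The building is $\mathbb R$, and the function attached to $x\in\Omega$ is
$$h_x(\nu)=\max(\nu-v(x),\,0).$$
It is minimal at every $\nu\le v(x)$. After adding $\varepsilon|\nu|$ with $0<\varepsilon<1$, the minimum is attained only at $\nu(x)=\min(0,v(x))$.

Triangulate $\mathbb R$ by the integers. To the edge $[-1,0]$ we attach the scheme
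$$\mathbb P^1\times\operatorname{Spec}\mathcal O_F[t_0,t_1]/(t_0t_1-\varpi)$$
with the $\mathbb G_m$-action $s\cdot(y,t_0,t_1)=(sy,s^{-1}t_0,st_1)$ and the invariant function $x=y/t_1$. Where $y\ne0,\infty$, the invariants are generated by $t_1/y=1/x$ and $t_0y=\varpi x$, whose product is $\varpi$. This is the usual model of the annulus $-1\le v(x)\le0$. Gluing such annuli to the unit disc gives a model of $\mathbb A^1$ whose special fibre is a half-infinite chain of projective lines.

The compact group $\mathcal O_F^\times$ acts on this model. No formal model of $\mathbb A^1$ carries an action of $F^\times$. Indeed, multiplication by $\varpi$ would fix the section $x=0$, so it would be an automorphism of a lattice in the cotangent space at $0$.

## 3. Notations

* $F$ is a non-archimedean local field of any characteristic, with valuation $v$. The completion of its maximal unramified extension is $\breve F$, with residue field $k$.
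* $E$ is a finite separable extension of $\breve F$, which we enlarge when necessary. Its ring of integers is $O$, with uniformizer $\varpi$.
* $K$ always denotes a complete algebraically closed extension of $E$ with value group $\mathbb R$. Analytic spaces are Berkovich spaces.
* $J$ is a connected reductive group over $F$. We fix a maximal split torus $S$, with relative Weyl group $W$, and put $V=X_*(S)\otimes\mathbb R$.
* $G$ is a split connected reductive group over $O$ such that $J_E$ is a Levi subgroup of $G_E$.
* $X$ is a flag scheme of $G$, embedded equivariantly in the space of lines of a representation $N$ of $G$ on a finite free $O$-module. For $x\in X(K)$ we write $\hat x\in N\otimes K$ for a vector spanning $x$. The valuation of a vector is the least valuation of its coordinates.
* $\theta$ is a rational multiple of an $F$-rational character of $J$.

For an $F$-rational cocharacter $\rho$ of $J$ we put
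$$m(x,\rho)=(\text{largest weight of $\rho$ occurring in }\hat x)+\langle\theta,\rho\rangle .$$
This is the Hilbert–Mumford weight of $\rho^{-1}$. The point $x$ is *semistable* if $m(x,\rho)\ge0$ for all such $\rho$, and *stable* if $m(x,\rho)>0$ for all nontrivial ones. Let $\Omega\subset X_E^{\rm an}$ be the set of semistable points.

By Totaro's theorem, weak admissibility is semistability for a suitable ample linearization ([To, Theorem 3], [DOR, Theorem 9.7.3 and §9.8]). Thus every non-empty period domain of Rapoport and Zink is of the form $\Omega$, with $J=J_b$. When asking for stable points, one should first pass to the adjoint group of $G$.

Let $\mathcal B$ be the extended building of $J$ over $F$. It is a locally compact CAT(0) space on which $J(F)$ acts properly. The apartment $A$ of $S$ is an affine space under $V$. We choose signs so that $\rho(a)$ translates it by $v(a)\rho$. We use the following facts ([BT1, §7.4], [BT2, §§4.2, 5.1]).

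**(B1)** Any two facets lie in an apartment $gA$ with $g\in J(F)$. The normalizer of $S$ in $J(F)$ acts on $A$ through a discrete cocompact group of affine maps with linear parts in $W$. On $A\cap g^{-1}A$, the map $g$ agrees with an element of this normalizer.

**(B2)** If $\mathfrak c$ is an alcove of an apartment $A'$, there is a retraction $\mathcal B\to A'$ whose restriction to any apartment containing $\mathfrak c$ is induced by an element of $J(F)$.

**(B3)** For $E$ large enough there is a $J(F)$-equivariant map $\iota$ from $\mathcal B$ to the extended building of $G$ over $E$. It maps $A$ affinely into the apartment of a split maximal torus $T\supset S_E$, with linear part the inclusion of cocharacter spaces. There is a rational structure on $A$ for which $\iota$, the walls and the action of the normalizer are rational.

The map $\iota$ is composed of unramified descent, quasi-split descent and the inclusion of a Levi subgroup. After conjugation in $G(E)$ we may assume that $T$ is a split maximal torus of $G$ over $O$. Its apartment then contains a point $o_G$ with stabilizer $G(O)$.

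## 4. A convex function on the building

Let $\Pi\subset V^*$ be the finite set of all $(\chi+\theta)|_S$, where $\chi$ is a weight of $T$ in $N$.

**Lemma 4.1.** *There is a $W$-invariant rational polytope $Q\subset V^*$ with $0$ in its interior, such that for every non-empty $\Pi'\subset\Pi$ the following holds.*

*(a) If $0\in\operatorname{conv}(\Pi')+Q$, then $0\in\operatorname{conv}(\Pi')$.*

*(b) If $Q'$ is a face of $Q$, and some $\xi\ne0$ in $V$ is constant on $\Pi'$ and on $Q'$, then $0\notin\operatorname{conv}(\Pi')+Q'$.*

*Proof.* Write $V^*=V_1\oplus V_0$, where $V_1$ is spanned by the roots and $V_0$ is fixed by $W$. Choose a rational basis of $V_0$ and put
$$Q=\operatorname{conv}(W\omega_1)\times\bigl(\omega_0+[-\varepsilon,\varepsilon]^{\dim V_0}\bigr).$$
Fix a small rational $\varepsilon>0$. If $(\omega_1,\omega_0)$ is rational and close to $0$, with $\omega_1$ regular, then $0$ is interior to $Q$ and (a) holds.

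The direction of any face of $Q$ is spanned by roots and basis vectors. Suppose (b) fails, and take $\chi\in\Pi'$ and a vertex $\omega$ of $Q'$. Then $\chi+\omega$ lies in the sum of the directions of $\operatorname{conv}(\Pi')$ and $Q'$. This subspace is killed by $\xi$, so it is proper, and it belongs to a finite list independent of $(\omega_1,\omega_0)$. The vertex $\omega$ is the image of $(\omega_1,\omega_0)$ under one of finitely many affine automorphisms of $V^*$. It therefore suffices to choose $(\omega_1,\omega_0)$ outside finitely many proper affine subspaces. ∎

Fix a rational point $o\in A$ and let $C_o$ be its stabilizer. This group is compact, and by (B1) it permutes the apartments through $o$ transitively. Every compact subgroup of $J(F)$ lies in $C_o$ for a suitable choice of $S$ and $o$. We treat two cases at once.

* In the *general case*, $Q$ is as in 4.1 and $C=C_o$.
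* In the *stable case* we assume that all semistable points are stable, and we put $Q=\{0\}$ and $C=J(F)$.

Put $\|\xi\|=\max_{\omega\in Q}\langle\omega,\xi\rangle$. By (B1), the formula $d(g\nu,g\nu')=\|\nu'-\nu\|$, for $\nu,\nu'\in A$ and $g\in J(F)$, defines a $J(F)$-invariant function on $\mathcal B\times\mathcal B$. Let $\psi(\nu)=d(o,\nu)$.

**Lemma 4.2.** *The function $\psi$ is convex.*

*Proof.* Let $\nu$ be a point of an apartment $A'$. Let $r$ be the retraction onto $A'$ attached to an alcove whose closure contains $\nu$. Then $\psi(\nu)=d(r(o),\nu)$.

For any $\nu'\in A'$, cut the segment $[o,\nu']$ into pieces lying in closed alcoves. The map $r$ preserves the value of $d$ on each piece, so the triangle inequality in $A'$ gives $d(r(o),\nu')\le\psi(\nu')$. Thus $\psi|_{A'}$ has at each point a convex minorant touching it there, and so is convex. Every segment lies in an apartment. ∎

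The character $\theta$ defines an affine function on $\mathcal B$, which $J(F)$ changes only by constants. We put $\varphi=\theta+\psi$.

Consider the following hyperplanes of $A$:

* the walls;
* the hyperplanes $\langle\omega-\omega',\nu-o\rangle=0$, for distinct vertices $\omega,\omega'$ of $Q$;
* finitely many rational hyperplanes whose normals span $V^*$.

Their translates under the normalizer of $S$ cut $A$ into rational polytopes. By (B1) this extends to a $J(F)$-invariant cell decomposition of $\mathcal B$. Let $\Sigma$ be its barycentric subdivision.

The triangulation $\Sigma$ is locally finite and has finitely many $J(F)$-orbits of simplices. Every apartment is a subcomplex, and $\varphi$ is affine on each simplex. On any apartment the slopes of $\psi$ lie in $Q$, again by (B1). We enlarge $E$ so that $\iota$ maps all vertices in $A$ into $T(E)\,o_G$.

Let $\tau$ be a closed simplex with vertices $\nu_0,\dots,\nu_m$. A *frame* for $\tau$ is an element $g\in J(F)$ with $\tau\subset gA$. It determines cocharacters $\lambda_i$ of $T$ by $\iota(\nu_i)=g\lambda_i(\varpi)o_G$. Put
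$$U_\tau=\operatorname{Spec}O[t_0,\dots,t_m]/(t_0\cdots t_m-\varpi),\qquad H_\tau=\{s\in\mathbb G_m^{m+1}: s_0\cdots s_m=1\},$$
$$\Lambda(t)=\prod_i\lambda_i(t_i),\qquad Z_\tau=X\times_O U_\tau .$$
The torus $H_\tau$ acts on $Z_\tau$ by $s\cdot(y,t)=(\Lambda(s)^{-1}y,\,st)$. On the generic fibre, the map
$$p_\tau:Z_{\tau,E}\to X_E,\qquad (y,t)\mapsto g\Lambda(t)y,$$
is an $H_\tau$-torsor.

**Lemma 4.3.** *Let $g'$ be a second frame for $\tau$. Then $c(t)=\Lambda(t)^{-1}g^{-1}g'\Lambda'(t)$ extends to a morphism $U_\tau\to G$.*

*Proof.* The element $\lambda_i(\varpi)^{-1}g^{-1}g'\lambda'_i(\varpi)$ fixes $o_G$, so it lies in $G(O)$. On the open set where all $t_j$ with $j\ne i$ are invertible, we have
$$\Lambda(t)=\lambda_i(\varpi)\prod_{j\ne i}(\lambda_j-\lambda_i)(t_j),$$
and likewise for $\Lambda'$. Hence $c$ is regular there. These open sets cover the regular scheme $U_\tau$ outside codimension two, and $G$ is affine. ∎

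The isomorphism $(y,t)\mapsto(c(t)y,t)$ is $H_\tau$-equivariant and commutes with the maps $p_\tau$. We may therefore regard $Z_\tau$ as independent of the frame.

If $\sigma$ is a face of $\tau$, we embed $Z_\sigma$ in $Z_\tau$ by setting $t_i=1$ for $\nu_i\notin\sigma$. The open subscheme of $Z_\tau$ where these $t_i$ are invertible is
$$H_\tau\times^{H_\sigma}Z_\sigma\cong H'\times Z_\sigma, \tag{1}$$
where $H'$ is a complement of $H_\sigma$ in $H_\tau$. The *support* of a point $z$ of the special fibre of $Z_\tau$ is the face spanned by the $\nu_i$ with $t_i(z)=0$.

A point $(y,t)\in Z_\tau(\mathcal O_K)$ determines
$$x=p_\tau(y,t)\in X(K),\qquad \nu=\sum_i\frac{v(t_i)}{v(\varpi)}\,\nu_i\in\tau .$$
We call $(y,t)$ a *lift* of $(x,\nu)$, and the image of the closed point its *centre*. Since $X$ is proper, every pair $(x,\nu)\in X(K)\times\tau$ has a lift, which is unique up to $H_\tau(\mathcal O_K)$. Since $Z_\tau$ is flat, every point of its special fibre is a centre for some $K$. We put
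$$h_x(\nu)=-v\bigl(\Lambda(t)^{-1}g^{-1}\hat x\bigr),\qquad f_x=h_x+\varphi .$$
By 4.3 these are well defined functions on $\mathcal B$. A different choice of $\hat x$ changes them by a constant. For $\nu\in A$, the weight decomposition of $N$ gives
$$h_x(g\nu)=\max_\chi\Bigl(\langle\chi,\iota(\nu)-o_G\rangle-v\bigl((g^{-1}\hat x)_\chi\bigr)\Bigr). \tag{2}$$
Hence $f_x$ is convex and piecewise affine, and $f_x(\nu)-f_x(o)$ is continuous on $X_E^{\rm an}\times\mathcal B$.

We identify the directions in $\tau$ with the vectors $a\in\mathbb R^{m+1}$ satisfying $\sum a_i=0$. For a point $z$ of $Z_\tau$, let $\operatorname{wt}(z)$ be the set of weights of $T$ occurring in its component in $X$. Put
$$\ell_\chi(a)=\sum_i a_i\bigl(v(\varpi)\langle\chi,\lambda_i\rangle+\varphi(\nu_i)\bigr),\qquad D_z(a)=\max_{\chi\in\operatorname{wt}(z)}\ell_\chi(a),$$
$$R_z=\{a: a_i\ge0\text{ whenever }t_i(z)\ne0\}.$$
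Suppose $z$ is the centre of a lift of $(x,\nu)$. Then $R_z$ is the cone of directions pointing from $\nu$ into $\tau$. The weights which attain the maximum in (2) at this point are those in $\operatorname{wt}(z)$. So $D_z(a)$ is the derivative of $f_x$ at $\nu$ in the direction $a\in R_z$.

**Lemma 4.4.** *Let $z$ be the centre of a lift of $(x,\nu)$. Whether $\nu$ minimizes $f_x$ on $\mathcal B$ depends only on $z$. The points $z$ for which it does form an $H_\tau$-invariant constructible set.*

*Proof.* Invariance holds because $H_\tau(\mathcal O_K)$ permutes the lifts of $(x,\nu)$. By (1) we may assume that $z$ has support $\tau$. The finitely many simplices $\tau'\supset\tau$ then cover a neighbourhood of $\nu$. By convexity, $\nu$ is a minimum if and only if, for each $\tau'$, the image $z'$ of $z$ in $Z_{\tau'}$ satisfies $D_{z'}\ge0$ on $R_{z'}$. This is a constructible condition on $z$. ∎

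We call these points $z$ *good*.

**Proposition 4.5.** *A point $x$ is semistable if and only if $f_x$ attains a minimum. The minimum is then attained at a single point $\nu(x)$. The set $\Omega$ is open, and $x\mapsto\nu(x)$ is locally bounded on it.*

*Proof.* For $g\in J(F)$, let $\Pi_g\subset\Pi$ be the subset given by the weights of $g^{-1}\hat x$. Every $F$-rational cocharacter is conjugate under $J(F)$ to one of $S$. So $x$ is semistable if and only if $0\in\operatorname{conv}(\Pi_g)$ for all $g$, and stable if and only if $0$ is interior to all these polytopes.

Suppose $0\notin\operatorname{conv}(\Pi_g)$. By 4.1(a), which is trivial in the stable case, there is $\xi$ with $\max\langle\Pi_g,\xi\rangle+\|\xi\|<0$. By (2), $f_x(g(o+r\xi))$ tends to $-\infty$ as $r\to\infty$.

Now let $x$ be semistable. Suppose $f_x$ is bounded above on a sequence $c_j(o+\xi_j)$ tending to infinity, with $c_j\in C_o$. Passing to a subsequence, we may assume that $c_j\to c$ and that the directions of the $\xi_j$ converge to that of some $\xi\ne0$. By convexity and continuity, $f_x$ is bounded above on the ray $c(o+r\xi)$. But its slope at infinity on this ray is $\max\langle\Pi_c,\xi\rangle+\|\xi\|$, which is positive in both cases. This contradiction shows that $f_x$ attains a minimum.

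Suppose the minimum is attained at two points. It is then attained along a segment contained in a simplex $\tau$. Choose a frame $g\in C_o$ for $\tau$. Let $\xi\in V$ be the direction of the segment in this frame, and let $\nu$ be an interior point of the segment. On $gA$, the subdifferential of $h_x+\theta$ at $\nu$ is $\operatorname{conv}(\Pi')$ for some $\Pi'\subset\Pi$, and that of $\psi$ is a face $Q'$ of $Q$. Minimality gives
$$0\in\operatorname{conv}(\Pi')+Q'.$$
The two convex functions have constant sum along the segment, so both are affine along it. Hence $\xi$ is constant on $\Pi'$ and on $Q'$. In the general case this contradicts 4.1(b).

In the stable case it shows that $\xi$ vanishes on $\Pi'$. Then so does some nontrivial cocharacter $\rho$ of $S$. Let $(y,t)$ be a lift of $(x,\nu)$. The reduction of $y$ is fixed by $\rho$, with weight $-\langle\theta,\rho\rangle$. The fixed scheme $X^\rho$ is smooth over $O$, so there is $y'\in X^\rho(\mathcal O_K)$ with the same reduction. Put $x'=p_\tau(y',t)$. By 4.4, $\nu$ minimizes $f_{x'}$, so $x'$ is semistable. But $m(x',g\rho g^{-1})=0$, contrary to assumption.

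Finally, $f_x>f_x(\nu(x))$ on the compact unit sphere around $\nu(x)$. For all $x'$ near $x$ in $X_E^{\rm an}$, we therefore have $f_{x'}>f_{x'}(\nu(x))$ on this sphere. By convexity $f_{x'}$ attains its minimum inside it. ∎

## 5. Construction of the model

Let $Z_\tau^\circ\subset Z_\tau$ be the union of the generic fibre and the set of good points.

**Lemma 5.1.** *The set $Z_\tau^\circ$ is open.*

*Proof.* The set of good points is constructible. So it suffices to consider a point $(\bar y,\bar t)\in Z_\tau(k[[u]])$ whose closed point is good, and to show that its generic point is good.

Let $I=\{i:\bar t_i=0\}$. This set is not empty, say $0\in I$. Put $\varpi'=\varpi^{1/|I|}$ and $O'=O[\varpi']$. Lift $\bar y$ to $y\in X(O'[[u]])$, and lift $\bar t_j$ to $t_j\in O'[[u]]$ for $j\notin I$. Put
$$t_i=\varpi'\quad(i\in I,\ i\ne0),\qquad t_0=\varpi'\Big/\prod_{j\notin I}t_j .$$
For $\delta\ge0$, the formula
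$$v_\delta\Bigl(\sum c_nu^n\Bigr)=\min_n\bigl(v(c_n)+n\delta\bigr)$$
defines a valuation on the fraction field of $O'[[u]]$. Its value on any fixed element is continuous in $\delta$.

For small $\delta$ we have $v_\delta(t_0)>0$. So $(y,t)$ is integral for $v_\delta$, and it is a lift of a pair $(x_\delta,\nu_\delta)$. Its centre is the closed point of $(\bar y,\bar t)$ if $\delta>0$, and the generic point if $\delta=0$.

For any $\nu'\in\mathcal B$, the difference $f_{x_\delta}(\nu')-f_{x_\delta}(\nu_\delta)$ is continuous in $\delta$ by (2). It is non-negative for small $\delta>0$, hence also for $\delta=0$. ∎

**Proposition 5.2.** *The torus $H_\tau$ acts on $Z_\tau^\circ$ with finite stabilizers. There is a geometric quotient $Y_\tau=Z_\tau^\circ/H_\tau$, flat and quasi-projective over $O$, with generic fibre $X_E$. A point $x\in X(K)$ extends to an $\mathcal O_K$-point of $Y_\tau$ if and only if $x$ is semistable and $\nu(x)\in\tau$.*

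*Proof.* The vectors $a$ with $\sum a_i=0$ are the real cocharacters of $H_\tau$. Grade the homogeneous coordinate ring of $Z_\tau$ by giving $t_i$ the degree $a\mapsto a_i$, and the coordinates on $N_\chi$ the degree $-\ell_\chi/v(\varpi)$. This is the natural linearization of the action, twisted by a rational character. Let $\overline Y_\tau$ be the Proj of the part of degree zero. It is flat and projective over $O$, and it is the quotient of the $H_\tau$-semistable locus.

By the Hilbert–Mumford criterion for a torus, a point $z$ is $H_\tau$-semistable if and only if $0$ lies in
$$\operatorname{conv}\{\ell_\chi:\chi\in\operatorname{wt}(z)\}-\operatorname{cone}\{a_i:t_i(z)\ne0\},$$
and $H_\tau$-stable if and only if $0$ lies in the interior of this set. Equivalently, $D_z\ge0$, respectively $D_z>0$, on $R_z\setminus\{0\}$.

Points of the generic fibre have $R_z=\{0\}$, so they are $H_\tau$-stable. Good points are $H_\tau$-stable too, because $f_x$ is piecewise affine and its minimum is unique. The invariant open set $Z_\tau^\circ$ therefore has a geometric quotient $Y_\tau$. It is open in $\overline Y_\tau$, and its preimage is exactly $Z_\tau^\circ$.

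Given $x$, choose $\nu\in\tau$ minimizing the restriction $f_x|_\tau$. The centre $z$ of a lift of $(x,\nu)$ is $H_\tau$-semistable. So the lift maps to the unique $\mathcal O_K$-point of $\overline Y_\tau$ which extends $x$. That point lies in $Y_\tau$ if and only if $z$ is good, that is, if and only if $\nu$ minimizes $f_x$ on all of $\mathcal B$. ∎

Let $\sigma$ be a face of $\tau$. By (1), $Y_\sigma$ is the open subscheme of $Y_\tau$ consisting of the generic fibre and the points with support contained in $\sigma$. With the convention $Y_\emptyset=X_E$, we have $Y_\sigma\cap Y_{\sigma'}=Y_{\sigma\cap\sigma'}$. These inclusions are the identity on the generic fibre, so they are compatible. The $Y_\tau$ thus glue to a flat $O$-scheme $Y$, locally of finite type, with generic fibre $X_E$.

**Corollary 5.3.** *The action of $C$ on $X_E$ extends to $Y$. The analytic generic fibre of the $\varpi$-adic completion of $Y$ is $\Omega$.*

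*Proof.* If $g$ is a frame for $\tau$ and $c\in C$, then $cg$ is a frame for $c\tau$ with the same $\lambda_i$. The resulting isomorphism $Z_\tau\cong Z_{c\tau}$ preserves good points, since $\varphi\circ c-\varphi$ is constant. This gives the action.

By 5.2, the completion of $Y_\tau$ has as generic fibre the compact analytic domain
$$\Omega_\tau=\{x\in\Omega:\nu(x)\in\tau\}.$$
We have $\Omega_\tau\cap\Omega_{\tau'}=\Omega_{\tau\cap\tau'}$. By 4.5, every point of $\Omega$ has a neighbourhood in $X_E^{\rm an}$ covered by finitely many $\Omega_\tau$. So the space glued from the $\Omega_\tau$ is $\Omega$. ∎

Let $O'$ be a complete discrete valuation ring with uniformizer $\varpi'$. We call an $O'$-scheme *strictly semistable* if it is Zariski locally smooth over schemes $\operatorname{Spec}O'[t_0,\dots,t_r]/(t_0\cdots t_r-\varpi')$. The same term is used for formal schemes.

**Theorem 5.4.** *Let $C$ be a compact subgroup of $J(F)$. If all semistable points are stable, we also allow $C=J(F)$. Then there are a finite separable extension $E'/E$ and a separated, strictly semistable formal scheme $\mathfrak X$ over $\mathcal O_{E'}$ with an action of $C$, such that:*

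1. *the generic fibre of $\mathfrak X$ is $C$-equivariantly isomorphic to $\Omega_{E'}$;*
2. *the irreducible components of the special fibre are smooth and proper over $k$.*

We prove this in section 7, after examining the singularities of $Y$.

## 6. Toric charts

We recall the toric schemes over $O$ of [KKMS, IV.3]. Let $L$ be a lattice of monomials with a primitive element $e$. Let $\Gamma\subset\operatorname{Hom}(L,\mathbb R)$ be a pointed rational polyhedral cone on which $e\ge0$. Then
$$Y_\Gamma=\operatorname{Spec}O[L\cap\Gamma^\vee]/(e-\varpi)$$
is normal and flat over $O$. Rational subdivisions of $\Gamma$ give proper modifications. The normalized blow-up of a monomial ideal is given by the domains of linearity of its order function on $\Gamma$.

We call $\Gamma$ *vertical* if $e>0$ on $\Gamma\setminus\{0\}$. It is then the cone over the polytope $\Gamma\cap\{e=1\}$, and the generic fibre of $Y_\Gamma$ is a torus. We call an $O$-scheme *toroidal* if it is Zariski locally isomorphic to open subschemes of products $Y_\Gamma\times\mathbb A^r$ with $\Gamma$ vertical.

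Take a closed point of the special fibre of $Y$. Let $\tau$ be its support and let $z=(y,0)\in Z_\tau^\circ(k)$ lie above it. The point $y$ lies in a translate of the big cell of $X$ by an element of the Weyl group. This is an affine space over $O$ whose coordinates are eigenfunctions of $T$, with roots as weights. Call $u_i$ the coordinates which do not vanish at $y$, and $w_j$ the others. Then
$$Z'=\operatorname{Spec}O[u_i^{\pm1},\,w_j,\,t_0,\dots,t_m]/(t_0\cdots t_m-\varpi)$$
is an $H_\tau$-invariant neighbourhood of $z$, and each monomial has a degree in $X^*(H_\tau)$.

The stabilizer $\Delta$ of $z$ is the common kernel of the characters $\deg u_i$. It is finite by 5.2. Let $L$ be the lattice of Laurent monomials of degree zero, and let $e=t_0\cdots t_m$. Let $\Gamma$ be the cone of linear forms $\gamma$ given by
$$\gamma(u_i)=0,\qquad\gamma(w_j)\ge0,\qquad\gamma(t_i)\ge0 .$$
Such a form is determined by its restriction to $L$, because $\Delta$ is finite.

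**Lemma 6.1.** *A neighbourhood of the given point of $Y$ is isomorphic to an open subscheme of $Z'/H_\tau=Y_\Gamma$. The charts can be chosen so that only finitely many graded rings $\mathcal O(Z')$ occur.*

*Proof.* All stabilizers on $Z'$ lie in $\Delta$, so $Z'\to Z'/H_\tau$ is a geometric quotient. Hence $(Z'\cap Z_\tau^\circ)/H_\tau$ is open both in $Y$ and in $Z'/H_\tau$. The ring of invariants is spanned by the monomials of degree zero, which gives $Y_\Gamma$. For the last statement, there are finitely many $J(F)$-orbits of simplices, and we use translates of one frame within each orbit. ∎

The cone $\Gamma$ need not be vertical, and the divisors $w_j=0$ depend on the chart. A blow-up removes this difficulty.

Each vertex of $\Sigma$ is the barycentre of a cell. We call the dimension of that cell its *colour*. Colours are preserved by $J(F)$, and the vertices of a simplex have distinct colours. For a family $\mathbf n$ of non-negative integers indexed by the colours, put
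$$t^{\mathbf n}=\prod_i t_i^{\,\mathbf n(\text{colour of }\nu_i)}\quad\text{on }Z_\tau .$$
Let $\mathcal I_{\mathbf n}\subset\mathcal O_{Y_\tau}$ be the ideal of invariant functions which are divisible by $t^{\mathbf n}$ on $Z_\tau^\circ$. These ideals glue to a $C$-invariant ideal on $Y$, and it contains a power of $\varpi$.

By 6.1 there is an integer $M\ge2$ which kills all the groups $\Delta$. Let $Y'\to Y$ be the normalized blow-up of the product of all $\mathcal I_{\mathbf n}$ for which the entries of $\mathbf n$ are less than $M$.

**Proposition 6.2.** *The scheme $Y'$ is toroidal, and finitely many cones suffice for its charts.*

*Proof.* We work on a chart $Y_\Gamma$ as above. For $\eta\in X^*(H_\tau)$, let $\mathcal M_\eta$ be the set of monomials of degree $\eta$ in the $u_i^{\pm1},w_j,t_i$. Put
$$g_\eta(\gamma)=\min_{f\in\mathcal M_\eta}\gamma(f)\qquad(\gamma\in\Gamma).$$
This function depends only on the image of $\eta$ in $X^*(\Delta)$.

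The degrees of the $t_i$ generate $X^*(H_\tau)$. So the degrees of our monomials $t^{\mathbf n}$ represent every element of $X^*(\Delta)$. In particular each $\mathcal M_\eta$ contains a monomial free of the $w_j$. Therefore
$$\gamma(e)=0\ \Longrightarrow\ g_\eta(\gamma)=0\text{ for all }\eta. \tag{3}$$

The ideal $\mathcal I_{\mathbf n}$ is generated by $t^{\mathbf n}\mathcal M_\eta$, where $\eta=-\deg t^{\mathbf n}$. Hence $Y'$ is given by the coarsest subdivision of $\Gamma$ on which all $g_\eta$ are linear. A maximal cone of this subdivision has the form
$$\Gamma'=\{\gamma\in\Gamma:\ \gamma(f)\ge\gamma(f_\eta)\text{ for all $\eta$ and all }f\in\mathcal M_\eta\}$$
with suitable $f_\eta\in\mathcal M_\eta$.

Let $B$ be the set of $j$ such that $w_j$ divides no $f_\eta$. For $j\in B$ put $w_j'=w_j/f_{\deg w_j}\in L$. Then
$$L=L''\oplus\bigoplus_{j\in B}\mathbb Z\,w'_j,$$
where $L''$ consists of the elements of $L$ which involve no $w_j$ with $j\in B$.

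The inequalities $\gamma(w'_j)\ge0$, for $j\in B$, hold on $\Gamma'$. They allow us to replace $w_j$ by $f_{\deg w_j}$ in any monomial, without changing its degree or increasing its value. So $\Gamma'$ is defined by these inequalities, together with those of its defining inequalities which involve no $w_j$ with $j\in B$. In other words,
$$\Gamma'=\Gamma''\times\mathbb R_{\ge0}^B,\qquad Y_{\Gamma'}=Y_{\Gamma''}\times\mathbb A^B,$$
with $\Gamma''\subset\operatorname{Hom}(L'',\mathbb R)$.

It remains to see that $\Gamma''$ is vertical. Let $\gamma\in\Gamma'$ satisfy $\gamma(e)=0$. Then all $\gamma(t_i)$ vanish, and by (3) all $\gamma(f_\eta)$ vanish. Hence $\gamma(w_j)=0$ for $j\notin B$, and $\gamma$ is zero on $L''$.

The finiteness statement follows from 6.1. ∎

## 7. Proof of theorem 5.4

At a point of the special fibre of a toroidal scheme, consider the effective Cartier divisors supported on the special fibre. They are the divisors of monomials, so they determine the cone of the stratum through the point. They also determine the associated polytope together with its *integral structure*, the lattice of affine functions given by monomials. The monomials of two charts agree up to units (cf. [KKMS, II.1–2 and IV.3]).

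Call a simplex in such a polytope *$n$-unimodular* if it is unimodular for the lattice of points at which all these functions take values in $\frac1n\mathbb Z$. We use the theorem of Knudsen, Mumford and Waterman [KKMS, III, Theorem 4.1]: *a finite complex of rational polytopes with compatible integral structures has, for some $n\ge1$, a triangulation by $n$-unimodular simplices.*

Our scheme has infinitely many strata, and the group action must be preserved. So we need the following form of the theorem.

**Lemma 7.1.** *Let finitely many rational polytopes with integral structure be given. For some $n$, they have $n$-unimodular triangulations which are compatible with every isomorphism between two of their faces.*

*Proof.* Subdivide the polytopes barycentrically, and label each new vertex by the dimension of the face of which it is the barycentre. A labelled simplex has no non-trivial automorphisms, and its distinct faces have distinct sets of labels.

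We may therefore identify all simplices which are isomorphic as labelled simplices with integral structure. The result is a finite complex in which each simplex is embedded. Apply the theorem to this complex and pull the triangulation back. Isomorphisms between faces preserve barycentres and labels, so they preserve the result. ∎

*Proof of theorem 5.4.* We may assume that $C$ is the group of section 4. Apply 7.1 to the polytopes of the charts in 6.2. Let $E'/E$ be a separable extension of ramification index $n$, with ring of integers $O'$.

On a chart $Y_\Gamma\times\mathbb A^r$ of $Y'$, the triangulation defines a toric scheme over $O'$. It is proper over $Y_\Gamma\otimes O'$ and has the same generic fibre. It is strictly semistable, because the simplices are $n$-unimodular.

This construction depends only on the monomials up to units and on the triangulation. By 7.1 the local constructions therefore glue, and the action of $C$ lifts. We obtain a strictly semistable $O'$-scheme $Y''$ and a $C$-equivariant proper morphism $Y''\to Y\otimes O'$, which is an isomorphism on generic fibres. Let $\mathfrak X$ be the completion of $Y''$ along its special fibre. By 5.3 its generic fibre is $\Omega_{E'}$.

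The generic fibre of any quasi-compact open part of $\mathfrak X$ is an admissible open subset of $X_{E'}$, and hence is separated. An admissible formal scheme with separated generic fibre is separated [BL, Proposition 4.7]. So $\mathfrak X$ is separated.

Let $D$ be a component of the special fibre. It is smooth by strict semistability. Let $\sigma$ be the support of the image of its generic point in $Y$. Then $D$ lies over the finitely many $Y_\tau$ with $\tau\supset\sigma$, so it is of finite type. To show that $D$ is proper, it suffices to find a centre on $D$ for each valuation ring $R$ of $k(D)$ containing $k$.

The completed local ring of $Y''$ at the generic point of $D$ is a discrete valuation ring with residue field $k(D)$. Let $K_D$ be its fraction field, and let $K_D^+$ be the preimage of $R$ in it. Since $X$ is proper, the natural $K_D$-point of $\Omega_{E'}$ extends to a morphism from $\operatorname{Spa}(K_D,K_D^+)$ to the adic space of $X_{E'}$.

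Finitely many $\Omega_\tau$ cover a Berkovich neighbourhood of the image of the rank one point. The corresponding open subsets of the adic space therefore contain all its specializations. So the morphism factors through the adic generic fibre of $\mathfrak X$, and it induces a morphism $\operatorname{Spf}K_D^+\to\mathfrak X$. The image of the closed point is the required centre. ∎

## 8. Period domains over finite fields

Let $G_0$ be a connected reductive group over $\mathbb F_q$, and let $k=\overline{\mathbb F}_q$. A conjugacy class of cocharacters defines a flag variety $X_0$ over $k$ and a period domain $\Omega_0\subset X_0$ (cf. [Ra], [DOR]). These depend only on the adjoint group, so we assume that $G_0$ is adjoint.

By [Or, Theorem 2.1], there is an ample linearized line bundle on $X_0$ such that $\Omega_0$ is the set of points satisfying the Hilbert–Mumford inequality for all $\mathbb F_q$-rational cocharacters. We find its compactification inside the special fibre of a model, as happens for Drinfeld's space.

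**Theorem 8.1.** *There is a smooth proper variety $D$ over $k$, with an action of $G_0(\mathbb F_q)$, which contains $\Omega_0$ equivariantly as a dense open subset, and such that $D\setminus\Omega_0$ is a divisor with strict normal crossings.*

*Proof.* Take $F=\mathbb F_q((\pi))$. Let $J$, $G$, $X$ and $N$ be obtained by base change from $G_0$, $X_0$ and a very ample power of the line bundle, and put $\theta=0$. Let $S$ come from a maximal split torus of $G_0$. Let $o$ be the vertex with stabilizer $G_0(\mathbb F_q[[\pi]])$, so that $\iota(o)=o_G$. It is a vertex of $\Sigma$ of colour $0$. We carry out the construction in the general case, where $C$ contains $G_0(\mathbb F_q)$.

We have $Z_o=X$. Every simplex containing $o$ has a frame $g\in G_0(\mathbb F_q)$, because the facets around $o$ correspond to the parabolic subgroups of $G_0$. For a point $z$ of $X_0$, let $\Pi_g$ be the set of $S$-weights of $g^{-1}z$. If $x$ has reduction $z$, then by (2) the derivative of $f_x$ at $o$ in the direction $g\xi$ is $\max\langle\Pi_g,\xi\rangle+\|\xi\|$.

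Thus $z$ is good if and only if $0\in\operatorname{conv}(\Pi_g)+Q$ for all $g\in G_0(\mathbb F_q)$. By 4.1(a) this means that $z\in\Omega_0$. So $Y_o$ is smooth over $O$, with special fibre $\Omega_0$.

On $Y_o$ the ideals $\mathcal I_{\mathbf n}$ are powers of $(\varpi)$, and the polytopes are points. Hence $Y''\to Y\otimes O'$ is an isomorphism over $Y_o$. It follows that $\Omega_0$ is open in the special fibre of $\mathfrak X$. Its closure $D$ is a component of this fibre. It is stable under $G_0(\mathbb F_q)$, and it is smooth and proper by 5.4.

The component $D$ lies over the union of the $Y_\tau$ with $o\in\tau$. In this union, the complement of $Y_o$ is the zero set of the product of the $\mathcal I_{\mathbf n}$, where $\mathbf n$ runs through the unit vectors of the non-zero colours. These ideals become invertible on $Y''$. So the preimage of the complement is a union of components of the special fibre, none of which is $D$. Conversely, no other component meets $\Omega_0$.

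Therefore $D\setminus\Omega_0$ is the intersection of $D$ with the union of the other components. By strict semistability it is a divisor with strict normal crossings. ∎

## 9. The case of $\mathrm{PGL}_n$

In the following situation neither the blow-up nor the ramified extension is needed.

**Theorem 9.1.** *Let $J=G=\mathrm{PGL}_n$ and $\theta=0$, and assume that all semistable points are stable. Then $\Omega$ has a $\mathrm{PGL}_n(F)$-equivariant strictly semistable formal model over $\mathcal O_{\breve F}$, with proper components. Its dual complex is the Bruhat–Tits building of $\mathrm{PGL}_n(F)$.*

*Proof.* Sections 4 and 5 do not use the colours. Since $\varphi=0$ and all vertices of the building are conjugate, we may apply these sections with $E=\breve F$ and with $\Sigma$ the simplicial structure of the building itself.

For a simplex $\tau$, choose the frame so that $\lambda_0=0$ and $\lambda_1,\dots,\lambda_m$ are distinct fundamental coweights. Then $\Lambda$ identifies $H_\tau$ with the centre $\mathbb G_m^{m+1}/\mathbb G_m$ of a Levi subgroup having $m+1$ blocks. Every root restricts on it to $0$ or to a difference $\epsilon_i-\epsilon_j$ of coordinate characters.

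A set of such differences which spans $X^*(H_\tau)\otimes\mathbb Q$ is the edge set of a connected graph on the blocks, so it generates $X^*(H_\tau)$. Hence the finite groups $\Delta$ of section 6 are trivial. The chart $Z'/H_\tau$ is then the product of $U_\tau$, a torus and an affine space. So $Y$ is already strictly semistable. Separatedness of its completion and properness of the components follow as in section 7.

The points with support $\tau$ form the quotient of an open subset of $X_k$. This subset contains the generic point of $X_k$, since in every frame the weight polytope of that point is invariant under the Weyl group and so contains $0$. Thus there is exactly one irreducible stratum for each simplex $\tau$, and the components passing through it are those of the vertices of $\tau$. ∎

The hypothesis holds for $X=\mathrm{Gr}(r,n)$ with $r$ prime to $n$. Indeed, a subspace $x$ is semistable if and only if $\dim(x\cap U)\le\frac rn\dim U$ for all $F$-rational subspaces $U$, and equality is impossible for $0<\dim U<n$. For $r=1$ the map $x\mapsto\nu(x)$ is the usual map from Drinfeld's space to the building.
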